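# Holomorphic automorphisms of ℂ\*×ℂ\* preserve the Haar form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every holomorphic automorphism of $(\mathbb C^*)^2$ preserves $dz\wedge dw/(zw)$ up to sign. Hence $(\mathbb C^*)^2$ does not have the density property. More generally, every biholomorphism between smooth affine surfaces preserves the logarithmic pluricanonical forms. We also show that a Runge Fatou–Bieberbach domain in $\mathbb C^2$ cannot omit two lines. The main tool is a non-squeezing theorem for holomorphically convex balls, proved with special Lagrangian tori.

## 1. Introduction

Kaliman, Kutzschebauch and Leuenberger [KKL] classified the affine surfaces that are quasi-homogeneous under flows of complete *algebraic* vector fields. Their larger program is to find the exact relations between the holomorphic flexibility properties of surfaces. Chief among these is the *density property*: the Lie algebra generated by complete holomorphic vector fields is dense in the space of all holomorphic vector fields. To disprove it for a highly symmetric surface, one must control arbitrary transcendental flows.

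The test case is the torus. Forstnerič and Kutzschebauch [FK, Problem 2.9] ask whether $(\mathbb C^*)^n$, $n\ge2$, has the density property, a problem that "is well known and seems notoriously difficult". They record the conjecture that every holomorphic automorphism preserves the Haar form up to sign. Rosay and Rudin [RR] asked the related question whether a Fatou–Bieberbach domain in $\mathbb C^2$ can omit both coordinate axes.

### Previous results

The best earlier results that I know of are these.

* Peschl and Nishimura [Ni] determined the automorphisms of $\mathbb C^2$ that preserve both axes and have constant Jacobian. They preserve the Haar form.
* Andersén [An] proved that complete *algebraic* vector fields on $(\mathbb C^*)^n$ preserve the Haar form. Varolin [Va] proved that $(\mathbb C^*)^n$ has the volume density property.
* Kaliman and Kutzschebauch [KK] proved that the surface $x+y+xyz=1$ lacks the *algebraic* density property.
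* Integrable pluricanonical forms are biholomorphic invariants, and they give rigidity in logarithmic general type (Sakai [Sa]). The torus has no nonzero such forms.
* M. McLean [McM] proved that logarithmic Kodaira dimension is a symplectic invariant of acyclic affine surfaces.

### New results

**Theorem A.** *Every holomorphic automorphism $F$ of $(\mathbb C^*)^2$ satisfies*
$$F^*\frac{dz\wedge dw}{zw}=\pm\frac{dz\wedge dw}{zw}.$$
*Hence every complete holomorphic vector field on $(\mathbb C^*)^2$ is divergence free, and $(\mathbb C^*)^2$ does not have the density property.*

Thus holomorphic flexibility and the volume density property together do not imply the density property for Stein surfaces.

Let $Y$ be a smooth affine surface, and $\bar Y$ a smooth completion with simple normal crossing (SNC) boundary $D$. The space
$$R_m(Y)=H^0(\bar Y,m(K_{\bar Y}+D))$$
of *logarithmic $m$-canonical forms* on $Y$ is independent of the completion. Its growth defines the logarithmic Kodaira dimension $\bar\kappa(Y)$.

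A *Runge embedding* $F:Y'\to Y$ of Stein surfaces is an injective holomorphic map such that $F^*\mathcal O(Y)$ is dense in $\mathcal O(Y')$. Every biholomorphism is one.

**Theorem B.** *If $F:Y'\to Y$ is a Runge embedding of smooth affine surfaces, then $F^*R_m(Y)\subset R_m(Y')$ for all $m$. In particular, the logarithmic canonical ring, the logarithmic plurigenera and $\bar\kappa$ are biholomorphic invariants of smooth affine surfaces.*

The case $\bar\kappa(Y)=2$ is classical. The cases $\bar\kappa(Y)=0,1$ rest on an analogue of Koebe's one-quarter theorem and of Gromov's non-squeezing theorem.

Let $\mathbb B\subset\mathbb C^2$ be the unit ball, with coordinates $\zeta=(\zeta_1,\zeta_2)$. A *Runge ball* in a Stein surface $Y$ is an injective holomorphic map $f$ from a neighbourhood of $\bar{\mathbb B}$ to $Y$ such that $f(\bar{\mathbb B})$ is $\mathcal O(Y)$-convex. A smooth affine surface is *log Calabi–Yau* if it has an SNC completion with $K_{\bar Y}+D\sim0$.

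**Theorem C.** *Let $Y$ be an affine log Calabi–Yau surface and $0\ne\Omega\in R_1(Y)$. There is a class $\tau\in H_2(Y,\mathbb Z)$ such that every Runge ball $f$, with $f^*\Omega=h\,d\zeta_1\wedge d\zeta_2$, satisfies*
$$|h(0)|\le C_0\Big|\int_\tau\Omega\Big|,$$
*where $C_0$ is an absolute constant. If $h$ is constant, then $\pi|h|\le|\int_\tau\Omega|$.*

**Corollary D.**

1. *A smooth affine surface with $\bar\kappa\ge0$ does not have the density property and admits no Runge embedding of $\mathbb C^2$. Hence a smooth affine surface with the density property contains a Zariski open cylinder $B\times\mathbb C$.*
2. *A nonempty algebraic curve in $\mathbb C^2$ is omitted by some Runge domain biholomorphic to $\mathbb C^2$ if and only if a polynomial automorphism maps it onto a line.*
3. *The complements of two smooth cubics in $\mathbb P^2$ are biholomorphic if and only if the cubics are projectively equivalent.*
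4. *For $t\ne0,1$ let $Y_t=\{xy=(z-1)(z-t)\}\subset\mathbb C^2\times\mathbb C^*$. Then $Y_t$ and $Y_s$ are biholomorphic if and only if $s=t^{\pm1}$.*

Part 1 applies to every smooth surface in [KKL] with a circular boundary graph, since a boundary cycle on a rational surface gives $R_1\ne0$. Part 4 answers a question in a footnote of [KKL]: surfaces on their list with the same topology and boundary graph can have analytic moduli.

We do not settle the conjecture for $n\ge3$, or the Rosay–Rudin question for non-Runge domains.

### Method

Holomorphic convexity lets us extend the Euclidean Kähler form of a Runge ball to a Kähler form that is standard at infinity. We show that special Lagrangian tori for this form pass arbitrarily close to the centre of the ball. Their total $\Omega$-area is a fixed period, so the monotonicity formula bounds the size of the ball.

This follows the pattern of Gromov's non-squeezing proof [Gr]. The deformation theory is R. McLean's [McR], in the almost Calabi–Yau form described in [Au]. Spreading one special Lagrangian torus over a surface by viewing it as a holomorphic curve is an idea used by Collins, Jacob and Lin [CJL] for Ricci-flat metrics. Our metric is not Ricci-flat, and the rotated complex structure need not be integrable.

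Sections 2–4 prove Theorem A. Sections 5–7 prove the remaining statements. All surfaces are connected, and $dd^c=\frac i2\partial\bar\partial$.

## 2. Runge balls

Let $\sigma$ be a holomorphic $m$-canonical form on a Stein surface. For a Runge ball $f$ write $f^*\sigma=\sigma_f\,(d\zeta_1\wedge d\zeta_2)^m$, and put
$$\|\sigma\|=\sup_f|\sigma_f(0)|\in[0,\infty].$$

**Lemma 2.1.** *Let $f$ be a Runge ball in a Stein surface $Y$.*

(a) *If $a+r\bar{\mathbb B}\subset\bar{\mathbb B}$ with $r>0$, then $\zeta\mapsto f(a+r\zeta)$ is a Runge ball.*

(b) *If $p:Y'\to Y$ is a holomorphic map of Stein surfaces and $f=p\circ f'$ with $f'$ holomorphic near $\bar{\mathbb B}$, then $f'$ is a Runge ball in $Y'$.*

(c) *If $F:Y\to Y''$ is a Runge embedding, then $F\circ f$ is a Runge ball. Hence $\|F^*\sigma\|\le\|\sigma\|$ for forms $\sigma$ on $Y''$.*

*Proof.* Let $K=f(\bar{\mathbb B})$. By the Oka–Weil theorem, the components of $f^{-1}$ are uniform limits on $K$ of global functions. This gives (a).

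The same theorem, applied to a locally constant function, shows that a compact set which is relatively open in its hull equals its hull. In (b), the hull of $f'(\bar{\mathbb B})$ lies in $p^{-1}(K)$, in which $f'(\bar{\mathbb B})$ is relatively open. In (c), the hull of $F(K)$ meets the open set $F(Y)$ only in $F(K)$. ∎

The next lemma is the usual rescaling from the proof of Bloch's theorem.

**Lemma 2.2.** *For each $m\ge1$ there is $c_m>0$ with the following property. If $f$ is a Runge ball with $\sigma_f(0)\neq0$, there is a Runge ball $\tilde f$ such that $\sigma_{\tilde f}$ has no zeros on $\bar{\mathbb B}$ and*
$$|\sigma_{\tilde f}(0)|\ge c_m|\sigma_f(0)|,\qquad \big|\nabla\log|\sigma_{\tilde f}|\big|\le1\ \text{ on }\mathbb B .$$

*Proof.* Let $a$ maximize $(1-|\zeta|)^{2m}|\sigma_f(\zeta)|$ on $\bar{\mathbb B}$. Put $d=1-|a|$, $M=4^m$, $f_1(\zeta)=f(a+d\zeta/2)$ and $h=\sigma_{f_1}$. Then $|h(0)|\ge|\sigma_f(0)|/M$, and $|h|\le M|h(0)|$ on $\mathbb B$.

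Cauchy's estimate gives $|dh|\le2M|h(0)|$ on $\frac12\mathbb B$. With $r=1/(4M)$ it follows that $|h|\ge|h(0)|/2$ and $|dh/h|\le4M$ on $r\bar{\mathbb B}$. Take $\tilde f(\zeta)=f_1(r\zeta)$ and $c_m=r^{2m}/M$. ∎

**Lemma 2.3.** *Let $f$ be a Runge ball in $Y$. Let $\varphi$ be a smooth exhaustion of $Y$ that is strictly plurisubharmonic outside a compact set. There is a Kähler form $\omega$ on $Y$ such that $f^*\omega=dd^c|\zeta|^2$ on $\mathbb B$, and $\omega$ is a positive constant multiple of $dd^c\varphi$ outside a compact set.*

*Proof.* Fix a smooth convex function $k$ with $k=0$ on $(-\infty,0]$, $k'>0$ on $(0,\infty)$ and $k'=1$ on $[1,\infty)$. Let $f$ be defined and injective on $(1+3\delta)\mathbb B$, and put $K=f(\bar{\mathbb B})$.

Since $K$ is holomorphically convex, there is a smooth strictly plurisubharmonic function $\rho$ on $Y$ that is negative on $K$ and positive outside $f((1+\delta)\mathbb B)$ [Hö, Theorem 5.1.6]. Let $\chi_1$ be a cutoff function supported in $f((1+3\delta)\mathbb B)$ and equal to $1$ on $f((1+2\delta)\mathbb B)$. For large $N_1$,
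$$\psi=\chi_1|f^{-1}|^2+N_1k(\rho)$$
is strictly plurisubharmonic on $Y$, and it equals $|f^{-1}|^2$ near $K$.

Choose $c$ so that $\varphi<c$ on $K$ and $\varphi$ is strictly plurisubharmonic on $\{\varphi\ge c\}$. Let $\chi_2$ have compact support and equal $1$ on $\{\varphi\le c+1\}$. For large $N_2$, the form $\omega=dd^c(\chi_2\psi+N_2k(\varphi-c))$ has the required properties. ∎

## 3. Special Lagrangian tori

Let $Y$ be a complex surface with a Kähler form $\omega$ and a nowhere vanishing holomorphic 2-form $\Omega=\alpha+i\beta$. A *special torus* is a smoothly embedded real 2-torus on which $\omega$ and $\beta$ vanish.

### 3.1. The rotated almost complex structure

Define the function $\lambda>0$ by $(\lambda\omega)^2=\alpha^2$, and let $g$ be the Hermitian metric of $\lambda\omega$. On each tangent space there are complex linear coordinates $x_j+iy_j$ in which $g$ is Euclidean and $\Omega=(dx_1+i\,dy_1)\wedge(dx_2+i\,dy_2)$. Then
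$$\alpha=dx_1\wedge dx_2-dy_1\wedge dy_2,\qquad \Theta:=\lambda\omega-i\beta=(dx_1+i\,dx_2)\wedge(dy_1-i\,dy_2).$$

So $\alpha=g(J\cdot,\cdot)$ defines an almost complex structure $J$ compatible with the symplectic form $\alpha$. The form $\Theta$ is a nowhere vanishing $(2,0)$-form for $J$, so $c_1(J)=0$. A real 2-plane is a $J$-complex line exactly when $\Theta$ vanishes on it.

Thus *the special tori are the embedded $J$-holomorphic tori*. We orient them by $\alpha$. They are calibrated by $\alpha$, so a special torus $L$ has $g$-area $\int_L\alpha=\int_L\Omega$.

By an *irreducible $J$-curve* we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface. Its genus is that of the domain. We use three standard facts in real dimension four; see [Gr], [Hu] and [MS, §2.6 and Appendix E].

* **Compactness.** Suppose a sequence of $J$-holomorphic tori of class $\tau$ stays in a compact set. Then a subsequence converges in the Hausdorff metric to a connected union of distinct irreducible $J$-curves $C_1,\dots,C_r$ of genus at most one, with $\tau=\sum m_j[C_j]$ and $m_j\ge1$.
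* **Positivity.** Distinct irreducible $J$-curves have nonnegative intersection number. It is zero only if they are disjoint.
* **Adjunction.** When $c_1=0$, an irreducible $J$-curve $C$ of genus one has $C\cdot C\ge0$, with equality only if it is embedded.

### 3.2. Deformations

Let $u:\Sigma\to Y$ be a $J$-holomorphic map from a closed connected Riemann surface. For a section $v$ of $u^*TY$ put $\theta=\omega(v,du\,\cdot)$. The form $\Theta(v,du\,\cdot)$ has type $(1,0)$ and real part $\lambda\theta$. Therefore
$$\Theta(v,du\,\cdot)=\lambda(\theta+i*\theta),\qquad\beta(v,du\,\cdot)=-\lambda*\theta. \tag{1}$$
Since $\omega$ and $\beta$ are closed, a variation $u_t$ with initial velocity $v$ satisfies
$$\frac d{dt}\Big|_{t=0}(u_t^*\omega,-u_t^*\beta)=\mathcal D\theta:=(d\theta,\ d(\lambda*\theta)). \tag{2}$$

The elliptic operator $s\mapsto d(\lambda*ds)$ is an isomorphism from functions modulo constants onto exact 2-forms. Hence $\mathcal D$ maps onto pairs of exact 2-forms, and $\theta\mapsto[\theta]$ is an isomorphism
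$$\ker\mathcal D\cong H^1(\Sigma,\mathbb R). \tag{3}$$

**Lemma 3.1.** *Let $L$ be a special torus and $W$ a neighbourhood of $L$. There is a neighbourhood $W'$ of $L$ with the following property. Let $\omega'$ and $\Omega'$ be a Kähler form and a holomorphic volume form on $W$, possibly for another complex structure. Suppose they are sufficiently $C^\infty$-close to $\omega,\Omega$, and that $\int_L\omega'=\int_L\operatorname{Im}\Omega'=0$. Then every point of $W'$ lies on a special torus for $(\omega',\Omega')$ that is contained in $W$ and isotopic to $L$.*

*Proof.* Let $\nu$ be the normal bundle of $L$. By (1), $v\mapsto\theta$ is a bundle isomorphism $\nu\to T^*L$.

If $\mathcal D\theta=0$, the $(1,0)$-form $\xi=\theta+i*\theta$ satisfies
$$\bar\partial\xi=-i\,d\log\lambda\wedge*\theta .$$
This is a real-linear Cauchy–Riemann equation for $\xi$. By the similarity principle [MS, §2.3], a nonzero solution has only isolated zeros, each of positive index. The canonical bundle of a torus has degree zero, so there are no zeros. By (3) the kernel is two-dimensional. Hence for every $p\in L$, evaluation $v\mapsto v(p)$ is an isomorphism from the kernel onto $\nu_p$.

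For a small section $v\in C^{2,1/2}(\nu)$ let $e_v=\exp v:L\to W$. Consider the map
$$v\longmapsto\big(e_v^*\omega',\ -e_v^*\operatorname{Im}\Omega',\ v(p)\big).$$
By the period assumption, its first two components are exact 2-forms of class $C^{1,1/2}$. When $(\omega',\Omega')=(\omega,\Omega)$, it vanishes at $v=0$, and we have just shown that its derivative there is invertible. The inverses are uniformly bounded in $p$, because $L$ is compact.

By the implicit function theorem, for all nearby $(\omega',\Omega')$ the map takes every value $(0,0,n)$ with $n\in\nu_p$ and $|n|<\delta$, where $\delta>0$ is independent of $p$. The resulting tori $e_v(L)$ are pseudoholomorphic, hence smooth. Let $W'$ be the $\delta$-tube around $L$. ∎

**Lemma 3.2.** *Let $S\subset Y$ be the union of the images of all nonconstant $J$-holomorphic maps $\mathbb P^1\to Y$. If $Q\subset Y$ is open and $\Pi:Q\to\mathbb R^3$ is smooth, then $\Pi(S\cap Q)$ has measure zero.*

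For $Y=(\mathbb C^*)^2$ the set $S$ is empty, because $\pi_2(Y)=0$. So this lemma is not needed for Theorem A.

*Proof.* Let $\mathcal M$ be the space of these maps, and $D_u$ the linearization of $\bar\partial_J$ at $u\in\mathcal M$.

Take $v\in\ker D_u$ and a variation $u_t$ with initial velocity $v$. Then $\bar\partial_Ju_t=O(t^2)$. Since $\Theta$ has type $(2,0)$, also $u_t^*\Theta=O(t^2)$. Thus $\mathcal D\theta=0$ by (2), and $\theta=0$ by (3). By (1), $v$ is tangent to $u$ wherever $du\ne0$, which is a dense set.

Let $\mathcal M_k=\{u:\dim\ker D_u=k\}$. For $u\in\mathcal M_k$, Lyapunov–Schmidt reduction gives a smooth $k$-dimensional manifold $M$ of smooth maps that contains a neighbourhood of $u$ in $\mathcal M$. It is defined by requiring $\bar\partial_Ju'$ to lie, in a local trivialization, in a fixed complement of $\operatorname{im}D_u$ consisting of smooth sections.

For $u'\in M\cap\mathcal M$ we have $\ker D_{u'}\subset T_{u'}M$, with equality if $u'\in\mathcal M_k$. So the evaluation map $\mathrm{ev}:M\times\mathbb P^1\to Y$ has rank at most two at $(u',x)$ whenever $u'\in M\cap\mathcal M_k$ and $du'(x)\ne0$. By continuity this holds for all $x$.

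Each $\mathcal M_k$ is covered by countably many such $M$. Hence $\Pi(S\cap Q)$ consists of critical values of countably many smooth maps $\Pi\circ\mathrm{ev}$. Sard's theorem finishes the proof. ∎

### 3.3. Filling the surface with tori

We say that $(Y,\Omega)$ satisfies **condition (T)** if there are a class $\tau\in H_2(Y,\mathbb Z)$ and a smooth exhaustion $\varphi$, strictly plurisubharmonic outside a compact set, with this property:

> For every compact $K\subset Y$ there is a compact $K'\subset Y$ such that every point of $Y\setminus K'$ lies on a torus in $Y\setminus K$ that is special for $(dd^c\varphi,\Omega)$ and has class $\tau$.

**Proposition 3.3.** *Let $Y$ be a Stein surface and let $(Y,\Omega)$ satisfy (T). Let $\omega$ be any Kähler form that is a positive constant multiple of $dd^c\varphi$ outside a compact set. Then the union $U$ of the special tori for $(\omega,\Omega)$ of class $\tau$ is dense in $Y$.*

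*Proof.* The set $U$ is nonempty by (T) and open by Lemma 3.1. Since $\tau$ is represented outside every compact set,
$$\tau\cdot c=0\quad\text{for all }c\in H_2(Y,\mathbb Z). \tag{4}$$
We show that $\partial U\subset S$. Let $q\in\partial U$, and choose special tori $L_k$ of class $\tau$ with points $q_k\in L_k$ tending to $q$.

*The tori stay in a compact set.* Choose a compact $K$ that contains all the $q_k$ and outside which $\omega$ is a constant multiple of $dd^c\varphi$. Take $K'$ from (T). If $L_k\not\subset K'$, then $L_k$ meets a special torus $L'\subset Y\setminus K$. By (4) and positivity, $L_k=L'$. This contradicts $q_k\in K$. Hence $L_k\subset K'$ for all $k$.

*The limit.* By compactness a subsequence converges to a connected curve $\sum m_jC_j$ of class $\tau$. Say $q\in C_1$, and suppose $q\notin S$. Then $C_1$ has genus one, and by (4)
$$0=m_1\,C_1\cdot C_1+\sum_{j>1}m_j\,C_j\cdot C_1 .$$
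All terms are nonnegative, so $C_1\cdot C_1=0$. By adjunction, $C_1$ is a special torus.

By Lemma 3.1, for large $k$ the point $q_k$ lies on a special torus isotopic to $C_1$. By (4) and positivity, that torus is $L_k$. Hence $[C_1]=\tau$ and $q\in U$. This is impossible, since $U$ is open. So $\partial U\subset S$.

*Density.* By Lemma 3.2, in any coordinate cube almost every segment parallel to a given axis misses $S$. The indicator function of $U$ is constant on each such segment, so its distributional partial derivatives vanish. Since $Y$ is connected, this function is almost everywhere constant. As $U$ is open and nonempty, it has full measure. ∎

## 4. Non-squeezing and the proof of Theorem A

**Proposition 4.1.** *Let $Y$ be a Stein surface and let $(Y,\Omega)$ satisfy (T). Then*
$$\|\Omega\|\le\frac{e}{\pi c_1}\int_\tau\Omega .$$
*If $f$ is a Runge ball with $\Omega_f$ constant, then $\pi|\Omega_f|\le\int_\tau\Omega$.*

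*Proof.* Let $f$ be a Runge ball, put $h=\Omega_f$, and suppose $|\nabla\log|h||\le\Lambda$ on $\mathbb B$. We prove
$$\pi e^{-\Lambda}|h(0)|\le\int_\tau\Omega. \tag{5}$$
The first assertion then follows from Lemma 2.2 with $\Lambda=1$. The second is the case $\Lambda=0$.

Take $\omega$ from Lemma 2.3 and identify $\mathbb B$ with its image. On $\mathbb B$ we have $\lambda=|h|$, so $g$ is $|h|$ times the Euclidean metric. By Proposition 3.3, there are points $a\in\mathbb B$ arbitrarily close to $0$ that lie on special tori $L$ of class $\tau$.

On $L\cap\mathbb B$ the $g$-area measure is $d\mu=|h|\,dA$, where $dA$ is Euclidean area. Since $L$ is calibrated, it is stationary for $g$-area. In Euclidean terms,
$$\int_L\big(\operatorname{div}_LV+\langle\nabla\log|h|,V\rangle\big)\,d\mu=0 \tag{6}$$
for every real vector field $V$ with compact support in $\mathbb B$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $0<r<1-|a|$ put
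$$s=\frac{|\zeta-a|}r,\qquad V=\chi(s)(\zeta-a),\qquad I(r)=\int_L\chi(s)\,d\mu .$$
Then $\operatorname{div}_LV\ge2\chi(s)+s\chi'(s)$ and $rI'(r)=-\int_Ls\chi'(s)\,d\mu$. So (6) gives
$$0\ge2I-rI'-\Lambda rI .$$
Thus $e^{\Lambda r}r^{-2}I(r)$ is nondecreasing. Its limit as $r\to0$ is $|h(a)|\int_{\mathbb R^2}\chi(|x|)\,dx$. Also $I(r)\le\operatorname{Area}_g(L)=\int_\tau\Omega$. Letting $\chi$ increase to the indicator of $[0,1)$, we get
$$\pi r^2e^{-\Lambda r}|h(a)|\le\int_\tau\Omega .$$
Let $a\to0$ and $r\to1$ to obtain (5). ∎

**Proof of Theorem A.** Let $\Omega=dz\wedge dw/(zw)$ and $\varphi=(\log|z|)^2+(\log|w|)^2$. The tori $\{|z|=r_1,\ |w|=r_2\}$ are special for $(dd^c\varphi,\Omega)$, so (T) holds. Hence $\|\Omega\|<\infty$.

For $a\in(\mathbb C^*)^2$ put
$$f_a(\zeta)=\big(a_1(1+\zeta_1/2),\ a_2(1+\zeta_2/2)\big).$$
The set $f_a(\bar{\mathbb B})$ is convex and lies in $(\mathbb C^*)^2$. So $f_a$ is a Runge ball, and $\Omega_{f_a}(0)=1/4$.

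Let $F$ be an automorphism and write $F^*\Omega=H\Omega$. Since $F\circ f_a$ is a Runge ball, $|H(a)|\le4\|\Omega\|$ for every $a$. By Liouville's theorem $H$ is constant. The map $F$ acts by $\pm1$ on $H_2((\mathbb C^*)^2,\mathbb Z)=\mathbb Z\tau$, and $\int_\tau\Omega\ne0$. Hence $H=\pm1$.

By continuity the sign is $+$ along any flow, so complete fields are divergence free. The divergence-free fields form a proper closed Lie subalgebra, so the density property fails. ∎

## 5. Proof of Theorem C

We use Goodman's theorem [Go]: in any smooth completion of an affine surface, the boundary is connected and is the support of an effective ample divisor.

By Proposition 4.1 it suffices to verify (T) for a nonzero constant multiple of $\Omega$. Since $K_{\bar Y}+D\sim0$ and $D$ is connected, the adjunction formula shows that $D$ is a smooth elliptic curve or a cycle of rational curves. In both cases we construct tori from circle actions and moment maps, as Goldstein and Gross do [Gs].

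### 5.1. Elliptic boundary

Scale $\Omega$ so that $D=\mathbb C/(\mathbb Z+\mathbb Zt)$ with flat coordinate $w$, and $2\pi i\operatorname{Res}\Omega=dw$. Give the ample bundle $\mathcal O(D)$ a metric of positive curvature. Let $s$ be its canonical section and put $\varphi=|s|^{-2}$. This is a strictly plurisubharmonic exhaustion of $Y$.

Let $N=\mathcal O(D)|_D$ be the normal bundle, with local fibre coordinate $\xi$ and induced norm $|\cdot|_N$. Off the zero section, consider the Kähler form and volume form
$$\omega_0=dd^c|\xi|_N^{-2},\qquad\Omega_0=\frac{d\xi\wedge dw}{2\pi i\,\xi}.$$
Let $V$ generate the fibre rotation with period one. Then $\iota_V\Omega_0=dw$, and $\iota_V\omega_0$ is a constant multiple of $d|\xi|_N^{-2}$. So the tori
$$L_c=\{|\xi|_N=1,\ \operatorname{Im}w=c\}$$
are special for $(\omega_0,\Omega_0)$. They cover the compact unit circle bundle.

Let $E$ be a smooth tubular neighbourhood map from a neighbourhood of the zero section into $\bar Y$, inducing the identity on $D$ and on $N$. Put $E_\varepsilon(\xi)=E(\varepsilon\xi)$. In local holomorphic coordinates $(w,u)$ with $D=\{u=0\}$,
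$$E(w,\xi)=\big(w+O(|\xi|),\ \xi+O(|\xi|^2)\big).$$
Hence $(w\circ E_\varepsilon,\ \varepsilon^{-1}u\circ E_\varepsilon)\to(w,\xi)$ with all derivatives as $\varepsilon\to0$. It follows that on the shell $\{\frac12\le|\xi|_N\le2\}$ the pulled-back complex structures converge smoothly to that of $N$, and
$$\varepsilon^2E_\varepsilon^*dd^c\varphi\to\omega_0,\qquad E_\varepsilon^*\Omega\to\Omega_0 .$$

The first of these forms is exact. The period $\int_{L_c}E_\varepsilon^*\Omega$ is independent of $\varepsilon$ by homotopy, so it equals the real number $\int_{L_c}\Omega_0$. Thus Lemma 3.1 applies to each $L_c$.

Finitely many of the resulting neighbourhoods $W'$ cover the unit circle bundle. So for all small $\varepsilon$, every unit vector lies on a torus in the shell that is special for the pulled-back pair and isotopic to the $L_c$. Every point of $Y$ near $D$ has the form $E_\varepsilon(\xi)$ with $|\xi|_N=1$ and $\varepsilon$ small. The images of these tori under $E_\varepsilon$ therefore give (T).

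### 5.2. A cycle of rational curves

Write $D=\sum D_i$. The surface $\bar Y$ is rational. Indeed, its Kodaira dimension is $-\infty$, and its Albanese map is constant because it contracts the ample support $D$.

By [GHK, Proposition 1.3], after blowing up nodes of $D$ we may assume that $(\bar Y,D)$ has a *toric model*. This means that $\bar Y$ is obtained from a smooth projective toric surface by successively blowing up smooth points of the strict transform of the toric boundary, and that $D$ is the final strict transform. Scale $\Omega$ so that it is the pullback of the Haar form.

The compact torus $T=(S^1)^2$ acts near each node of $D$, in toric coordinates $(u,v)$. Let $G_i\subset T$ be the circle that fixes the $i$-th toric boundary component pointwise. Its action lifts through the blow-ups on that component, and the other blow-ups occur away from it. So $G_i$ acts holomorphically near $D_i$, fixes $D_i$ pointwise, and preserves $D$ and $\Omega$.

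*An invariant potential.* Let $A$ be an effective ample divisor with support $D$. Give $\mathcal O(A)$ a metric of positive curvature and start with $\varphi=-\log|s_A|^2$. Near a node,
$$\varphi=-a\log|u|^2-b\log|v|^2+\psi,$$
with $\psi$ smooth and strictly plurisubharmonic. Put $\varrho=|u|^2+|v|^2$. In this chart, replace $\psi$ by a regularized maximum of
$$\psi+\delta\chi\log\varrho\qquad\text{and}\qquad\varrho-M .$$
Here $\chi$ is a cutoff equal to $1$ near the node, $\delta>0$ is small, and $M$ is large. The new $\psi$ is smooth and strictly plurisubharmonic. It is unchanged near the edge of the chart and equals $\varrho-M$ near the node. Thus we may assume that $\varphi$ is $T$-invariant on a small bidisc around each node.

Choose $G_i$-invariant neighbourhoods $N_i$ of the $D_i$ so thin that their pairwise intersections lie in these bidiscs. On $N_i\setminus D$, average $\varphi$ over $G_i$. The averages agree on overlaps, where averaging changes nothing.

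After shrinking the neighbourhoods, extend the result smoothly over $Y$ and call it $\varphi$ again. It is an exhaustion. Near $D$, the form $dd^c\varphi$ extends across $D$ to a Kähler form $\bar\omega$ that is $G_i$-invariant near $D_i$.

*Tori near a node.* The form $\Omega=\pm du\wedge dv/(uv)$ is real on each $T$-orbit in $\{uv\neq0\}$. The restriction of $d^c\varphi$ to an orbit is invariant, hence closed. So these orbits are special.

*Tori along $D_i$.* Let $V_i$ generate $G_i$ with period $2\pi$, and let $w_i$ be a primitive character trivial on $G_i$. Then $w_i$ maps $D_i$ minus its nodes isomorphically onto $\mathbb C^*$, and
$$\iota_{V_i}\operatorname{Im}\Omega=\pm\,d\log|w_i| .$$
Near $D_i$ there is a moment map $\mu_i$, with $d\mu_i=\pm\iota_{V_i}\bar\omega$ and $\mu_i|_{D_i}=0$. Since $G_i$ rotates the normal direction, for one choice of sign $\mu_i$ has a normally nondegenerate minimum along $D_i$.

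For $r$ in a compact subset of $(0,\infty)$ and small $c>0$, the set
$$\{|w_i|=r,\ \mu_i=c\}$$
is therefore a small circle bundle over a circle in $D_i$. It is a torus tangent to $V_i$, and both $\iota_{V_i}\bar\omega$ and $\iota_{V_i}\operatorname{Im}\Omega$ vanish on it. So it is special.

The tori of these two kinds cover a punctured neighbourhood of $D$, and those through points tending to $D$ tend to $D$. Near either end of $D_i$, a torus of the second kind is a $T$-orbit. Hence all of them are homologous up to sign, and the orientation convention $\int\alpha>0$ fixes the sign. This proves (T), and Theorem C. ∎

## 6. Proof of Theorem B

We use the following standard facts about smooth affine surfaces.

* Dominant morphisms pull logarithmic forms back to logarithmic forms, and finite étale covers preserve $\bar\kappa$ [Ii, Chapter 11].
* If $\bar\kappa=0$, the nef part of the Zariski decomposition of $K_{\bar Y}+D$ is numerically trivial [Ka], [Mi].
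* If $\bar\kappa=1$, there is a morphism onto a smooth curve with general fibre $\mathbb C^*$ [Ka], [Mi].

### 6.1. Bounded forms are logarithmic

**Proposition 6.1.** *Let $\sigma$ be a holomorphic $m$-canonical form on a smooth affine surface $Y$. If $\|\sigma\|<\infty$, then $\sigma\in R_m(Y)$.*

*Proof.* Let $A$ be an effective very ample divisor with support $D$, and let $D_i$ have multiplicity $a$ in $A$. Choose $g_1,g_2\in H^0(\bar Y,A)\subset\mathcal O(Y)$ such that $g_1$ has a pole of order exactly $a$ along $D_i$ and $g_2/g_1$ is nonconstant on $D_i$. At all but finitely many points $p\in D_i$, the functions $u=g_1^{-1/a}$ and $w=g_2/g_1$ are local coordinates on $\bar Y$, with $D=\{u=0\}$.

Fix such a point $p$ and a small $c>0$. For $q\in Y$ near $p$, define $f_q$ in these coordinates by
$$u=u(q)(1+c\zeta_1)^{-1/a},\qquad w=\frac{w(q)+c\zeta_2}{1+c\zeta_1}.$$
With $G=(g_1,g_2):Y\to\mathbb C^2$ we have $G\circ f_q(\zeta)=G(q)+c\,g_1(q)\zeta$. This is a Runge ball in $\mathbb C^2$. By Lemma 2.1(b), $f_q$ is a Runge ball in $Y$.

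Write $\sigma=H\,(du\wedge dw/u)^m$. Then $|\sigma_{f_q}(0)|=(c^2/a)^m|H(q)|$. So $H$ is bounded near $p$ and extends holomorphically across $D$ there.

Thus $\sigma$ extends to a holomorphic section of $m(K_{\bar Y}+D)$ outside a finite set. It extends everywhere by Hartogs' theorem, and it is algebraic because $\bar Y$ is projective. ∎

### 6.2. Enough logarithmic forms are bounded

**Lemma 6.2.** *A smooth affine surface $Y$ with $\bar\kappa(Y)=0$ and a nowhere vanishing $\Omega\in R_1(Y)$ is log Calabi–Yau.*

*Proof.* On an SNC completion write $\operatorname{div}\Omega=Z-P$, where $Z$ and $P$ are effective with no common component. Both are supported in $D$, and $P$ is reduced. Put $N=D-P$. Then $K_{\bar Y}+D\sim Z+N$, an effective divisor with support $N$. Its nef part is effective and numerically trivial, hence zero. So $N$ is negative definite or empty.

Suppose $N\ne0$. We find a component of $N$ to contract.

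If $Z\ne0$, some component $C$ of $Z$ has $Z\cdot C<0$. Then $K_{\bar Y}\cdot C=Z\cdot C-P\cdot C<0$ and $C^2<0$. So $C$ is a $(-1)$-curve, and $P\cdot C=0$.

If $Z=0$, then $P\neq0$, because the boundary supports an ample divisor. By connectedness some component $C$ of $N$ meets $P$. Then $K_{\bar Y}\cdot C=-P\cdot C<0$. So $C$ is a $(-1)$-curve, and $P\cdot C=1$.

In either case, contracting $C$ gives a smooth completion in which $P$ is still SNC and the remaining part of $N$ is still negative definite. Repeat until $N=0$. Then $D=P\sim-K_{\bar Y}$. ∎

**Proposition 6.3.** *Let $Y$ be a smooth affine surface with $\bar\kappa(Y)\ge0$. There are $l\ge1$ and $0\ne\sigma_0\in R_l(Y)$ such that $\|\sigma_0\rho\|<\infty$ for every $\rho\in R_k(Y)$, $k\ge0$.*

*Proof.* **Case $\bar\kappa=0$.** We show that every nonzero $\sigma\in R_m(Y)$, $m\geq1$, has $\|\sigma\|<\infty$.

Let $E\in|m(K_{\bar Y}+D)|$ be its divisor. The surface $Y_0=Y\setminus E$ is affine. An SNC completion of $Y_0$ is given by a morphism $\mu:\bar Y_0\to\bar Y$ that blows up only points over $E$. On it, the divisor of $\sigma$ as a logarithmic form is supported in $\mu^{-1}(E)$, so it is at most a multiple of $\mu^*E$. Hence $\bar\kappa(Y_0)=0$.

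Let $Y_1$ be a connected component of the variety of $m$-th roots of $\sigma$ in the canonical bundle of $Y_0$. It is a finite étale cover of $Y_0$, so it is affine with $\bar\kappa(Y_1)=0$. It carries a nowhere vanishing 2-form $\Omega$ whose $m$-th power is the pullback of $\sigma$. In particular $\Omega$ is logarithmic. By Lemma 6.2 and Theorem C, $\|\Omega\|<\infty$.

By Lemma 2.2 it suffices to consider Runge balls on which $\sigma$ has no zeros. These lift to $Y_1$, and the lifts are Runge balls by Lemma 2.1(b). Therefore $\|\sigma\|\le c_m^{-1}\|\Omega\|^m$.

**Case $\bar\kappa=1$.** Let $p:Y\to B$ have general fibre $\mathbb C^*$. There are a hyperbolic affine Zariski open subset $B_0\subset B$ and a connected finite étale cover $B_1\to B_0$ with $Y\times_BB_1\cong B_1\times\mathbb C^*$. Any $\sigma\in R_m(Y)$ pulls back to a logarithmic form on this product, that is, to
$$\eta_\sigma\otimes(dw/w)^m ,$$
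where $\eta_\sigma$ is an $m$-differential on $B_1$ with poles of order at most $m$ at the punctures. In particular, ratios of elements of $R_m(Y)$ are pulled back from $B$. Consider the conditions:

(i) $\sigma$ vanishes on every component of $Y\setminus p^{-1}(B_0)$;

(ii) $\eta_\sigma$ has pole order less than $m$ at every puncture.

Each puncture imposes at most one linear condition. So does each component in (i), since the ratio of two forms that do not vanish on it is constant along it. The number of conditions is independent of $m$, while $\dim R_m(Y)$ is unbounded. Hence some nonzero $\sigma_0$ satisfies (i) and (ii). So does every product $\sigma=\sigma_0\rho$; let $m$ now be its weight.

By (ii), $\eta_\sigma$ is bounded in the Poincaré metric of $B_1$. By (i) and Lemma 2.2, it suffices to consider Runge balls $f$ contained in $p^{-1}(B_0)$.

Lift such a ball to $B_1\times\mathbb C^*$, and then to $\Delta\times\mathbb C^*$, where $\Delta=\{|z-2|<1\}\to B_1$ is a universal covering. Choose the covering and the lift $f'$ so that $f'(0)\in\{2\}\times\mathbb C^*$. Along $z=2$, the pullback of $\sigma$ equals $c\,(dz\wedge dw/zw)^m$, with $|c|$ bounded independently of $f$.

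The domain $\Delta\times\mathbb C^*$ is Runge in $(\mathbb C^*)^2$. By Lemma 2.1(b) and (c), $f'$ is a Runge ball in $(\mathbb C^*)^2$. Theorem C now bounds $|\sigma_f(0)|$.

**Case $\bar\kappa=2$.** This is the classical integrability argument. Since $K_{\bar Y}+D$ is big, for some $l$ there is a nonzero section $\sigma_0$ of $l(K_{\bar Y}+D)-D$. A product $\sigma=\sigma_0\rho$ of weight $m$ has pole order less than $m$ along $D$, so $\int_Y|\sigma|^{2/m}<\infty$. By the sub-mean value inequality and the injectivity of $f$,
$$|\sigma_f(0)|^{2/m}\le C\int_Y|\sigma|^{2/m}$$
with an absolute constant $C$. ∎

**Proof of Theorem B.** Let $0\ne\rho\in R_m(Y)$ with $m\geq1$, and take $\sigma_0$ from Proposition 6.3. By Lemma 2.1(c) and Proposition 6.1, the form $F^*\sigma_0\cdot(F^*\rho)^k$ is logarithmic on $Y'$ for every $k\ge0$.

The cases $k=0,1$ show that $F^*\rho$ is a rational section of $m(K_{\bar Y'}+D')$. Along each prime divisor of $\bar Y'$, with orders taken as sections of the logarithmic bundles,
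$$\operatorname{ord}(F^*\sigma_0)+k\operatorname{ord}(F^*\rho)\ge0\quad\text{for all }k .$$
Hence $\operatorname{ord}(F^*\rho)\ge0$, and $F^*\rho\in R_m(Y')$. ∎

## 7. Proof of Corollary D

**(1)** Choose $0\ne\sigma\in R_m(Y)$ with $m\geq1$. Since $R_m(\mathbb C^2)=0$, Theorem B excludes a Runge embedding of $\mathbb C^2$.

By Theorem B, the flow of a complete field $V$ preserves the finite-dimensional space $R_m(Y)$. Hence $\mathcal L_VR_m(Y)\subset R_m(Y)$. The fields with this property form a closed Lie subalgebra, and we show that it is proper.

Near a point where $\sigma\ne0$, choose coordinates with $\sigma=(dx\wedge dy)^m$. Then $\mathcal L_V\sigma=m(\operatorname{div}V)\sigma$. Global vector fields on a Stein manifold realize all finite jets at a point, so the forms $\mathcal L_V\sigma$ span an infinite-dimensional space. Thus the density property fails.

The last assertion follows from the Miyanishi–Sugie theorem [Mi]: a smooth affine surface with $\bar\kappa=-\infty$ contains a Zariski open cylinder.

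**(2)** Suppose a Runge domain biholomorphic to $\mathbb C^2$ omits the curve $A=\{P=0\}$. It is then Runge in $\mathbb C^2\setminus A$. By (1), this surface has $\bar\kappa=-\infty$, so it contains a cylinder. Hence $\mathbb C^2$ contains infinitely many disjoint closed algebraic curves isomorphic to $\mathbb C$ that miss $A$.

By the Abhyankar–Moh–Suzuki theorem, a polynomial automorphism takes one of them to $\{x=0\}$. On each of the others $x$ has no zeros, so it is constant, and they are vertical lines. Likewise $P$ is constant on each of them. Thus $P\in\mathbb C[x]$. By Picard's theorem, $P$ has only one distinct root.

Conversely, the automorphism
$$(x,y)\mapsto\big(xe^y,\ \tfrac12y-\tfrac32(xe^y-1)\big)$$
preserves $\{x=0\}$ and fixes $(1,0)$ with eigenvalues $\pm i/\sqrt2$. Its basin of attraction is a Runge domain biholomorphic to $\mathbb C^2$ [RR], [FK], and it omits that line.

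**(3)** Let $C$ be a smooth cubic, $Y=\mathbb P^2\setminus C$ and $R_1(Y)=\mathbb C\Omega$. In the exact sequence
$$0=H_3(\mathbb P^2)\to H_1(C)\to H_2(Y)\to H_2(\mathbb P^2)\to H_0(C),$$
the last map is multiplication by $3$. So the tube map $H_1(C)\to H_2(Y)$ is an isomorphism. The periods of $\Omega$ therefore form $2\pi i$ times the period lattice of $\operatorname{Res}\Omega$ on $C$.

By Theorem B, biholomorphic complements give homothetic lattices, hence isomorphic cubics. Isomorphic smooth plane cubics are projectively equivalent. The converse is clear.

**(4)** The surface $Y_t$ is the blow-up of $\mathbb P^1_x\times\mathbb P^1_z$ at $(0,1)$ and $(0,t)$, minus the strict transform of the toric boundary. It is log Calabi–Yau with $\Omega=dx\wedge dz/(xz)$. Its boundary graph is the cycle $((0,0,0,-2))$, of type (2b) in [KKL].

Up to homotopy, $Y_t$ is a 2-torus with two discs attached along the $x$-circle. So $H_2(Y_t,\mathbb Z)$ has a basis consisting of the torus class $\tau$ and the sphere $\Sigma$ swept out by the circles $|x|=|y|$ over an arc from $1$ to $t$. We have $\Sigma\cdot\Sigma=-2$, and $\tau$ generates the radical of the intersection form. With suitable orientations,
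$$\int_\tau\Omega=(2\pi i)^2,\qquad\int_\Sigma\Omega=2\pi i\log t .$$

A biholomorphism $Y_t\to Y_s$ sends $\tau$ to $\pm\tau$, and $\Sigma$ to $\pm\Sigma$ modulo $\tau$. By Theorem B it preserves $\Omega$ up to a constant, which must be $\pm1$. Thus $\log s\equiv\pm\log t$ modulo $2\pi i\mathbb Z$. Conversely, rescaling $z$ and $y$ gives $Y_t\cong Y_{1/t}$. ∎

### The hypotheses are needed

Consider Serre's example [Ha, Chapter VI]. The group $\Gamma=\{(\gamma,\bar\gamma):\gamma\in\mathbb Z[i]\}$ is generated by a complex basis of $\mathbb C^2$. So $\mathbb C^2/\Gamma\cong(\mathbb C^*)^2$, and the Haar form is a multiple of $d\zeta_1\wedge d\zeta_2$.

The tube $\{|\zeta_1|<\frac12\}\times\mathbb C$ injects into this quotient, and it contains linear images of $\bar{\mathbb B}$ with arbitrarily large Jacobian. Hence Theorem C fails for balls that are merely embedded.

The same quotient is also an algebraic affine-line bundle over an elliptic curve, and with that algebraic structure it has $\bar\kappa=-\infty$. Hence "affine" cannot be weakened to "quasi-projective and Stein" in Theorem B.

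## References

[An] E. Andersén, *Complete vector fields on $(\mathbb C^*)^n$*, Proc. Amer. Math. Soc. 128 (2000), 1079–1085.

[Au] D. Auroux, *Special Lagrangian fibrations, wall-crossing, and mirror symmetry*, arXiv:0902.1595.

[CJL] T. Collins, A. Jacob, Y.-S. Lin, *Special Lagrangian submanifolds of log Calabi–Yau manifolds*, Duke Math. J. 170 (2021); arXiv:1904.08363.

[FK] F. Forstnerič, F. Kutzschebauch, *The first thirty years of Andersén–Lempert theory*, Anal. Math. 48 (2022); arXiv:2111.08802.

[GHK] M. Gross, P. Hacking, S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS 122 (2015), 65–168.

[Go] J. E. Goodman, *Affine open subsets of algebraic varieties and ample divisors*, Ann. of Math. 89 (1969), 160–183.

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985), 307–347.

[Gs] M. Gross, *Examples of special Lagrangian fibrations*, arXiv:math/0012002.

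[Ha] R. Hartshorne, *Ample Subvarieties of Algebraic Varieties*, Lecture Notes in Math. 156, Springer, 1970.

[Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[Hu] C. Hummel, *Gromov's Compactness Theorem for Pseudo-holomorphic Curves*, Birkhäuser, 1997.

[Ii] S. Iitaka, *Algebraic Geometry*, Graduate Texts in Math. 76, Springer, 1982.

[Ka] Y. Kawamata, *On the classification of non-complete algebraic surfaces*, Lecture Notes in Math. 732, Springer, 1979, 215–232.

[KK] S. Kaliman, F. Kutzschebauch, *On the present state of the Andersén–Lempert theory*, arXiv:1003.3434.

[KKL] S. Kaliman, F. Kutzschebauch, M. Leuenberger, *Complete algebraic vector fields on affine surfaces*, arXiv:1411.5484.

[McM] M. McLean, *On the symplectic invariance of log Kodaira dimension*, arXiv:1211.2034.

[McR] R. C. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998), 705–747.

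[Mi] M. Miyanishi, *Open Algebraic Surfaces*, CRM Monograph Series 12, Amer. Math. Soc., 2001.

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., Amer. Math. Soc., 2012.

[Ni] Y. Nishimura, *Applications holomorphes injectives à jacobien constant de deux variables*, J. Math. Kyoto Univ. 26 (1986), 697–709.

[RR] J.-P. Rosay, W. Rudin, *Holomorphic maps from $\mathbb C^n$ to $\mathbb C^n$*, Trans. Amer. Math. Soc. 310 (1988), 47–86.

[Sa] F. Sakai, *Kodaira dimensions of complements of divisors*, in Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977, 239–257.

[Va] D. Varolin, *The density property for complex manifolds and geometric structures*, J. Geom. Anal. 11 (2001), 135–160.
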